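\documentclass[reqno,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\bd}{\mathbf{d_n}}
\newcommand{\GU}{G_{\bd}}
\newcommand{\GP}{G^P_{\bd}}
\newcommand{\dtv}{\mathrm d_{\mathrm{TV}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\bX}{\mathbf X}
\newcommand{\bZ}{\mathbf Z}

\title{When is the degree-restricted random process close to uniform?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

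\begin{abstract}
Molloy, Surya and Warnke proved that the degree-restricted random process is far from the uniform random graph with the same bounded degree sequence, provided that a linear number of vertices deviate from the most frequent degree~$d$. We show that any number $s\gg\sqrt n$ of such vertices suffices, and that this is best possible: for $d\le3$ the two models are contiguous if and only if $s=O(\sqrt n)$.

In particular, Wormald's 1999 conjecture that the random $d$-process is contiguous to the uniform random $d$-regular graph is true for $d=2$ and $d=3$, although Harangi and M\'arton recently refuted it for $d\ge31$. The main tool is a switching of trajectories that preserves their probability exactly.
\end{abstract}

\section{Introduction}
A random greedy algorithm is usually easy to run, but the distribution of its output can be hard to describe. A classical test case is the \emph{degree-restricted random $\bd$-process}, where $\bd=(d_1,\dots,d_n)$ is a graphic sequence. Call a vertex $v$ \emph{unsaturated} while its degree is below~$d_v$. Beginning with $n$ isolated vertices, the process keeps joining a uniformly random pair of non-adjacent unsaturated vertices until no such pair is left. It \emph{completes} if all vertices end up saturated. We write $\GP$ for its final graph conditioned on completing, and $\GU$ for a uniform random graph with degree sequence~$\bd$. The two models are \emph{contiguous} if the same properties hold in both with high probability (whp), i.e., with probability tending to one.

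The regular case $\bd=(d,\dots,d)$ with $d$ fixed is known as the $d$-process. Ruci\'nski and Wormald showed that whp it completes~\cite{RW92}, and that for $d\ge3$ its final graph is whp connected~\cite{RW02}. For $d=2$ the cycle structure was studied in~\cite{RW97,TWZ}. Wormald~\cite[Conjecture~6.3]{W99} conjectured that the $d$-process is contiguous to the uniform model for every fixed $d\ge2$. To our knowledge, all results on contiguity so far have been negative. Molloy, Surya and Warnke~\cite{MSW} ruled it out for bounded degree sequences in which no degree occurs more than $(1-\xi)n$ times, where $\xi>0$ is fixed. Harangi and M\'arton~\cite{HM} ruled it out for the $d$-process with $d\ge31$.

In this paper we replace the non-regularity assumption of~\cite{MSW} by an optimal one, and we prove Wormald's conjecture for $d=2,3$. Let $n_j$ be the number of vertices with $d_v=j$, and let $d=d(\bd)$ maximize~$n_d$. Vertices with $d_v=d$ are \emph{ordinary}, and the other
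\[ s=s(\bd):=n-n_d \]
vertices are \emph{special}. The assumption of~\cite{MSW} is thus $s\ge\xi n$.

\begin{theorem}[Square-root threshold]\label{thm:main}
For every integer $\Delta\ge1$ there are $c,C>0$ such that the following holds for graphic sequences $\bd\in\{1,\dots,\Delta\}^n$ with $n$ large.
\begin{enumerate}[(i)]
\item We have $1-\dtv(\GP,\GU)\le Ce^{-cs^2/n}$. In particular, $\GP$ and $\GU$ are not contiguous unless $s=O(\sqrt n)$.
\item If $d\le3$, then $1-\dtv(\GP,\GU)\ge ce^{-Cs^2/n}$. If $d\le 3$ and $s=O(\sqrt n)$, then $\GP$ and $\GU$ are contiguous.
\end{enumerate}
\end{theorem}

This decides contiguity for all bounded degree sequences whose most frequent degree is at most three. Since the $d$-process whp completes~\cite{RW92}, and uniform cubic graphs are whp Hamiltonian~\cite{RobW}, the case $s=0$ gives the following.

\begin{corollary}[Wormald's conjecture for $d=2,3$]
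For $d\in\{2,3\}$ and $dn$ even, the final graph of the $d$-process and the uniform random $d$-regular graph are contiguous. In particular, for even $n$ the final graph of the $3$-process is whp Hamiltonian.
\end{corollary}

Throughout, $m=\frac12\sum_vd_v$ and $n$ is large. Unless stated otherwise, implicit constants and the positive constants $c,C$ depend only on~$\Delta$; the latter may change from line to line.

\subsection{Edge-statistics: excess among special vertices}
Part~(i) comes from a simple statistic. For $W\subseteq[n]$, let $e_W(G)$ count the edges of $G$ inside~$W$, and put $D_W:=\sum_{v\in W}d_v$ and $\mu_W:=D_W^2/(4m)$.

\begin{theorem}[Excess of special edges]\label{thm:excess}
In the setting of Theorem~\ref{thm:main} there is $\alpha=\alpha(\Delta)>0$ such that, for every set $W$ of special vertices,
\[ \Pr\bigl(e_W(\GU)\ge(1+\alpha)\mu_W\bigr)+\Pr\bigl(e_W(\GP)\le(1+2\alpha)\mu_W\bigr)\le Ce^{-c|W|^2/n}. \]
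\end{theorem}

Taking all special vertices yields Theorem~\ref{thm:main}(i). The quantity $e_W-\mu_W$ is unchanged when $W$ is replaced by its complement, so we also recover the discrepancy in the number of `small edges' found in~\cite{MSW}. The proof rests on a short integral inequality, and is of the analytic kind asked for in~\cite[Section~6]{MSW}.

\subsection{Proof strategy: switching and swapping}
Most of the paper concerns part~(ii). Following~\cite{MSW}, we apply switchings to the trajectories of a relaxed process. There they reveal a bias, whereas we need to show that there is almost none. We do this in three steps.

First, we label each edge by the step at which it is added, and each vertex by a random step after its saturation. The probability of a labeled graph then depends only on the multiset of vertex labels. Second, we switch two edges and repair the labeling by swapping labels between two trees that grow from these edges. For $d\le3$ the trees are subcritical, and the repair fails with probability $O(1/n+s^2/n^2)$. Third, we prove a general criterion: a symmetric model that is this insensitive to switchings is contiguous to the uniform one when $s=O(\sqrt n)$.

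Several ingredients have precedents. Our vertex labels are an exact finite version of the auxiliary time that Harangi and M\'arton~\cite[Section~2]{HM} use on the limiting tree, and the Markov chain in Section~\ref{sec:chain} is theirs. Both are related to the phantom saturation times of R\'ath, Sz\H oke and Warnke~\cite{RSW}. The comparison with independent clocks in Section~\ref{sec:time} follows the balls-in-bins viewpoint of~\cite{RW23}. Swapping labels on a cluster is in the spirit of disagreement percolation~\cite{vdB} and cluster swapping~\cite{Sh}, and identity~\eqref{eq:KM} is a reflection argument of Karlin--McGregor type~\cite{KM}. The criterion draws on Friedgut's principle that symmetric functions of small total influence are governed by small subgraphs~\cite{Fr}, and on the Poisson picture behind small subgraph conditioning~\cite{RobW,J}.

\section{Relaxed process: main technical result}
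In this section we reduce Theorem~\ref{thm:main}(ii) to three statements, which are proved later.

\subsection{Definition: configurations and switchings}
Give each vertex $v$ a set of $d_v$ \emph{points}, indexed by $\mathbb Z/d_v\mathbb Z$. A \emph{configuration} is a perfect matching of all $2m$ points, which we also view as a multigraph on~$[n]$. Let $Q$ be the uniform measure on configurations, and let $Q_0$ be $Q$ conditioned on simplicity. Then $Q_0$ projects to the law of~$\GU$, and $Q(\text{simple})\ge c$; see~\cite{B80,W99}. A \emph{symmetry} is a permutation of the points that maps vertices onto vertices.

Let $a\ne x$ be points whose partners in $G$ are $b$ and~$y$. The \emph{switching} $G^{ax}$ has the edges $ax,by$ in place of $ab,xy$; if $x=b$, then $G^{ax}=G$. In a \emph{random switching} the pair $(a,x)$ is uniform and independent of everything else. For a probability measure $P$ on simple configurations we set
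\[ \cI(P):=\E\Bigl[\one_{\{G^{ax}\text{ simple}\}}\log_+\frac{P(G)}{P(G^{ax})}\Bigr], \]
where $G\sim P$, the switching is random, and $\log_+=\max\{\log,0\}$.

\subsection{Definition: relaxed process}
The \emph{relaxed process} of~\cite{MSW} joins a uniformly random pair of distinct unsaturated vertices at each step, adjacent or not. In both the relaxed and the standard process, a new edge uses a uniformly random free point at each end. Let $P^*$ be the law of the final configuration of the relaxed process, conditioned on completing and being simple. Let $P^{\rm st}$ be that of the standard process, conditioned on completing. Both laws are invariant under symmetries, so it makes no difference whether we compare them with $Q_0$ as laws of graphs or of configurations.

In either process, let $\Gamma_i$ be the number of unsaturated vertices just before step~$i$, and put $k_i:=m-i+1$. There are $2k_i$ free points at that moment, so
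\begin{equation}\label{eq:Gamma}
2k_i/\Delta\le\Gamma_i\le2k_i .
\end{equation}

\subsection{Main technical result: insensitivity to switchings}
\begin{theorem}[Main technical result]\label{thm:tech}
If $d\le3$, then $\cI(P^*)=O(1/n+s^2/n^2)$.
\end{theorem}

The next two results hold for every $d\le\Delta$. We prove them in Section~\ref{sec:criterion} and Appendix~\ref{sec:transfer}.

\begin{theorem}[Contiguity criterion]\label{thm:criterion}
Let $P$ be a probability measure on simple configurations that is invariant under symmetries.
\begin{enumerate}[(i)]
\item The relative entropy satisfies $\KL(P\|Q)\le C(1+n\cI(P))$.
\item If $s=O(\sqrt n)$ and $\cI(P)=O(1/n)$, then $P$ and $Q_0$ are contiguous.
\end{enumerate}
\end{theorem}

\begin{lemma}[Transfer]\label{lem:transfer}
With probability at least $c$, the relaxed process completes and is simple. Moreover, $P^{\rm st}\ge cP^*$ pointwise, and $P^{\rm st}$ and $P^*$ are contiguous.
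\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Contiguity is immediate from these three results. The inequality $\sum_G\min\{P(G),Q(G)\}\ge\frac12e^{-\KL(P\|Q)}$, see~\cite[Lemma~2.6]{Ts}, gives
\[ 1-\dtv(P^{\rm st},Q_0)\ge c\sum_G\min\{P^*(G),Q(G)\}\ge ce^{-Cs^2/n}.\qedhere \]
\end{proof}

\section{Core switching arguments}\label{sec:core}
In this section we prove Theorem~\ref{thm:tech}, up to one counting lemma.

\subsection{Preliminaries: labels and their probabilities}\label{sec:labels}
Consider a completed run of the relaxed process. Let $\ell(e)$ be the step at which the edge $e$ is added, and let $\sigma(v):=\max_{e\ni v}\ell(e)$. Take independent mean-one exponential variables $\xi_i,\xi_i',\zeta_v$, independent of the process, and define
\[ T_i:=\sum_{j\le i}\Bigl(\frac{\xi_j}{\Gamma_j}+\frac{\xi'_j}{\Gamma_j-1}\Bigr),\qquad
\ell(v):=\min\{i\le m:\ T_i\ge T_{\sigma(v)}+\zeta_v\}, \]
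with $\ell(v):=m+1$ if there is no such~$i$. Almost surely $\ell$ is a \emph{labeling} of the final configuration: it maps the edges bijectively to $[m]$ and the vertices to $[m+1]$, and $\ell(e)<\ell(v)$ whenever $v$ is an end of~$e$.

\begin{lemma}[Only the vertex labels matter]\label{lem:labels}
Let $\ell$ be a labeling of a loopless configuration~$G$. The probability that the relaxed process produces $(G,\ell)$ depends only on the multiset $\{\ell(v):v\in[n]\}$.
\end{lemma}
\begin{proof}
The edges of $G$ appear in the given order with probability
\begin{equation}\label{eq:order}
\prod_v\frac1{d_v!}\prod_{i=1}^m\frac2{\Gamma_i(\Gamma_i-1)} .
\end{equation}
Given this, the variables $\lambda_i:=e^{-(T_i-T_{i-1})}$ are independent, and $\lambda_i$ has density $\Gamma_i(\Gamma_i-1)\lambda^{\Gamma_i-2}(1-\lambda)$ on $[0,1]$. Suppose that $r_i$ vertices have label~$i$ and $M_i$ have a larger label. Exactly $M_i-\Gamma_i$ of the latter are saturated before step~$i$. As the $\zeta_v$ are memoryless, the vertex labels have conditional probability $\prod_i\E[(1-\lambda_i)^{r_i}\lambda_i^{M_i-\Gamma_i}]$. On multiplying by~\eqref{eq:order}, every $\Gamma_i$ cancels, and we are left with
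\[ \prod_v\frac1{d_v!}\prod_{i=1}^m2\int_0^1\lambda^{M_i-2}(1-\lambda)^{r_i+1}\dd\lambda.\qedhere \]
\end{proof}

\subsection{Definition: clusters}
Fix a simple configuration $G$, a labeling $\ell$, and edges $ab,xy$ whose points lie in four distinct vertices $A,B,X,Y$. For a point $z$, let $v(z)$ be its vertex and $\ell(z)$ the label of its edge. A pair of points $(z,z')$ is \emph{tight} if
\[ \max\{\ell(z),\ell(z')\}\ge\min\{\ell(v(z)),\ell(v(z'))\}. \]
Thus a pair is not tight exactly when both edge labels are allowed at both vertices. In particular, two points of one vertex never form a tight pair.

To \emph{enter} a pair $(z,z')$ means the following.
\begin{enumerate}[1.]
\item If $v(z)$ or $v(z')$ is special, report a \emph{block} and return.
\item If $(z,z')$ is not tight, return.
\item Otherwise create the \emph{node} $(v(z),v(z'))$. For $j=1,\dots,d-1$, examine the \emph{exit pair} $(z+j,z'+j)$. If it is tight, call its two edges an \emph{active pair}, and enter the pair formed by the partners of $z+j$ and $z'+j$.
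\end{enumerate}
Entering $(b,x)$ produces the \emph{first side}, and entering $(a,y)$ the \emph{second side}. Each side is a rooted tree of nodes, possibly empty or infinite. The \emph{cluster} is their union, with the two roots adjacent if both exist. Adjacent nodes are joined by two edges of $G$, one in each coordinate, namely an active pair or $ab,xy$. We call these the \emph{tree edges}.

\begin{definition}[Good and bad labelings]
The cluster is \emph{clean} if no vertex occurs in it twice, and every edge of $G$ between its vertices is a tree edge. The labeling is \emph{good} for $(a,x)$ if the cluster is clean and at least one side reports no block. Otherwise it is \emph{bad}.
\end{definition}

\subsection{Key lemmas: swapping and counting}
\begin{lemma}[Swapping]\label{lem:swap}
If $G^{ax}$ is simple, then there is an injection from the good labelings of $G$ to the labelings of $G^{ax}$ that preserves the multiset of vertex labels.
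\end{lemma}
\begin{proof}
Suppose that the first side reports no block. Give $ax$ the label $\ell(ab)$ and $by$ the label $\ell(xy)$. This exchanges the labels of the points $b,x$ and keeps those of $a,y$. On the first side, also exchange the two vertex labels in every node and the two edge labels in every active pair. If the first side reports a block, do the same on the second side instead, now giving $ax$ the label $\ell(xy)$ and $by$ the label $\ell(ab)$.

Since the cluster is clean, $A,B,X,Y$ can occur only in their own root nodes, and every non-tree edge at a cluster vertex leads out of the cluster. Hence the active edges are distinct and differ from $ab,xy$, so the exchanges are well defined. Every point whose edge label or vertex label changes belongs to a pair that is entered or examined on the swapped side. There are three kinds of such pairs.
\begin{itemize}
\item At a tight pair, both the edge labels and the vertex labels are exchanged.
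\item At a non-tight exit pair, only the vertex labels are exchanged.
\item At a non-tight entered pair, only the edge labels are exchanged, as its vertices lie outside the cluster.
\end{itemize}
In each case $\ell(z)<\ell(v(z))$ still holds at both points, and tightness is unaffected. So we obtain a labeling of~$G^{ax}$. The labels consulted on the other side do not change at all. Therefore entering $(b,x)$ and $(a,y)$ in the new labeled configuration produces the same nodes, active pairs and blocks. These tell us which side was swapped and how to undo the swap.
\end{proof}

Bad labelings will be more costly when a switched edge is added late. We measure this by
\[ \tau:=1+\log(m/k_i),\qquad\text{where } i=\max\{\ell(ab),\ell(xy)\}. \]
For the relaxed process with a random pair $(a,x)$, let $\mathrm{Bad}$ be the event that the process completes and is simple, the vertices $A,B,X,Y$ are distinct, and the labeling is bad. We prove the following in Section~\ref{sec:counting}.

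\begin{lemma}[Bad labelings are rare]\label{lem:bad}
If $d\le3$, then $\E[\tau\one_{\mathrm{Bad}}]=O(1/n+s^2/n^2)$.
\end{lemma}

\subsection{Comparing probabilities: proof of Theorem~\ref{thm:tech}}
\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Fix $G,a,x$ with $G$ and $G^{ax}$ simple, and put $\varrho:=P^*(G^{ax})/P^*(G)$. If $A,B,X,Y$ are not distinct, then $B=X$ or $A=Y$. In that case a symmetry maps $G$ to $G^{ax}$, and $\varrho=1$.

Otherwise write $\E'$ for expectation given $G,a,x$, and let $\pi:=\E'\one_{\mathrm{Bad}}$. Lemmas~\ref{lem:labels} and~\ref{lem:swap} give $\varrho\ge1-\pi$. For a second bound, take any ordering of the edges of $G$ and put $ax,by$ in the positions of $ab,xy$. Each $\Gamma_i$ changes by at most two, and only for $i\le\max\{\ell(ab),\ell(xy)\}$. By~\eqref{eq:Gamma}, this multiplies~\eqref{eq:order} by at least $e^{-C\tau}$. Hence $\varrho\ge\E'e^{-C\tau}$.

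If $\pi\le1/2$, then the first bound gives $\log(1/\varrho)\le2\pi$. If $\pi>1/2$, then the second bound and Jensen's inequality give $\varrho\ge\frac12\exp(-2C\,\E'[\tau\one_{\mathrm{Bad}}])$. As $\tau\ge1$, in both cases
\[ \log_+(1/\varrho)=O\bigl(\E'[\tau\one_{\mathrm{Bad}}]\bigr). \]
Now average over $G,a,x$, and apply Lemmas~\ref{lem:transfer} and~\ref{lem:bad}.
\end{proof}

\section{Process estimates}\label{sec:process}
This section collects the estimates that we need for both processes, and proves Theorem~\ref{thm:excess} along the way. Here $d$ is arbitrary. We use one result from~\cite[Appendix~A.3]{MSW}: the standard process completes with probability at least~$c$.

If step $i$ takes place, then its edge is chosen from $N_i$ pairs of vertices, where $\max\{1,\binom{\Gamma_i}2-\Delta\Gamma_i\}\le N_i\le\binom{\Gamma_i}2$. Hence
\begin{equation}\label{eq:N}
2/\Gamma_i^2\le1/N_i\le(1+C/k_i)\cdot2/\Gamma_i^2 .
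\end{equation}
Step $i$ always takes place when $k_i$ exceeds a suitable constant.

\subsection{Time scale and concentration}\label{sec:time}
Let $p_j(t):=e^{-t}t^j/j!$ and $q_j(t):=\sum_{0\le l<j}p_l(t)$, so that $\int_t^\infty p_j=q_{j+1}(t)$. Define
\[ \gamma_W(t):=\sum_{v\in W}q_{d_v}(t),\qquad\gamma:=\gamma_{[n]},\qquad R(t):=\int_t^\infty\gamma . \]
Then $\int_0^\infty\gamma_W=D_W$ and $-\gamma_W\le\gamma_W'\le0$. Since $q_{j-1}(t)\le Cq_j(t)/(1+t)$, we also have $1\le R(t)/\gamma(t)\le1+C/(1+t)$.

Define $\theta_i$ by $R(\theta_i)=2(m-i)$ for $0\le i<m$, and set $\theta_m:=\theta_{m-1}+1$. Let $I_i:=(\theta_{i-1},\theta_i]$ and $h_i:=|I_i|$. For $i<m$ we have $\int_{I_i}\gamma=2$ and $\int_{I_i}\gamma/R=\log(k_i/(k_i-1))$. It follows that, for all $i\le m$,
\begin{equation}\label{eq:h}
h_i=\Theta(1/k_i),\qquad\log(m/k_i)\le\theta_{i-1}=O(\log n),\qquad h_i/2\le e^{h_i}/\gamma(t)\ \text{ for }t\in I_i .
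\end{equation}
Step $i$ is \emph{early} if $k_i\ge\log^{10}n$, and \emph{late} otherwise. Let $\theta^*$ be $\theta_i$ for the last early step~$i$. The same identities give
\begin{equation}\label{eq:late}
\theta^*\ge\tfrac12\log n,\qquad\theta_m-\theta^*=O(\log\log n),\qquad h_i\le\frac1{k_i}+\frac C{k_i^2}+\frac C{k_i\log n}\ \text{ for late }i .
\end{equation}

\begin{lemma}[Concentration]\label{lem:conc}
In either process, let $\Gamma_i(W)$ count the unsaturated vertices of $W$ before an early step~$i$. For $0<\epsilon<1$,
\[ \Pr\bigl(|\Gamma_i(W)-\gamma_W(\theta_{i-1})|>\epsilon\gamma_W(\theta_{i-1})\bigr)\le n^C\exp\bigl(-c\epsilon^2\gamma_W(\theta_{i-1})\bigr). \]
\end{lemma}
\begin{proof}
Give each vertex $v$ an independent rate-one Poisson clock that is switched off after $d_v$ rings. Each ring comes from a uniformly random clock that is still on. Pairing consecutive rings gives a sequence of oriented edges. Orient the edges of our process at random. Any outcome of its first $i-1$ steps has probability $\prod_{j<i}(2N_j)^{-1}$, while the clocks produce it with probability at least $\prod_{j<i}\Gamma_j^{-2}$. By~\eqref{eq:N} the ratio is at most~$n^C$, so it suffices to treat the clocks.

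At time $t$, the number of rings still to come has mean $R(t)$, and the number of clocks of $W$ still on has mean $\gamma_W(t)$. Both are sums of independent variables in $[0,\Delta]$. Put $t_\pm:=\max\{\theta_{i-1}\pm\epsilon/4,0\}$, and note that $2k_i\ge\gamma_W(\theta_{i-1})$. By Chernoff bounds, the following holds except with probability $C\exp(-c\epsilon^2\gamma_W(\theta_{i-1}))$. At least $2k_i$ rings remain at time $t_-$, at most $2k_i$ remain at time $t_+$, and at both times the number of clocks of $W$ still on is within $\epsilon\gamma_W(\theta_{i-1})$ of $\gamma_W(\theta_{i-1})$. Monotonicity completes the proof.
\end{proof}

\subsection{Excess of special edges: proof of Theorem~\ref{thm:excess}}
\begin{proof}[Proof of Theorem~\ref{thm:excess}]
We may assume $|W|\ge\sqrt n$. Consider the probability densities $\phi:=\gamma_W/D_W$ and $\psi:=\gamma/(2m)\le1$. The functions $q_1,\dots,q_\Delta$ are linearly independent on $[0,1]$, and the coefficient of $q_d$ in $\psi-\phi$ is $n_d/(2m)\ge\Delta^{-2}$. Hence $\int_0^1(\phi-\psi)^2\ge5\alpha$ for some $\alpha=\alpha(\Delta)>0$. For a large constant $T=T(\Delta)$ we get
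\begin{equation}\label{eq:CS}
\int_0^T\frac{\phi^2}\psi=\int_0^T\frac{(\phi-\psi)^2}\psi+2\int_0^T\phi-\int_0^T\psi\ge1+4\alpha .
\end{equation}

Consider the steps of the standard process with $\theta_{i-1}\le T$. Given the past, step $i$ adds an edge inside $W$ with probability $\pi_i\ge\Gamma_i(W)(\Gamma_i(W)-1-\Delta)/\Gamma_i^2$. Apply Lemma~\ref{lem:conc} to $W$ and $[n]$ with a small constant~$\epsilon$. Except with probability $n^Ce^{-c|W|}$, we obtain from $\int_{I_i}\gamma=2$ and~\eqref{eq:CS} that
\[ \sum_i\pi_i\ge\frac{1-O(\epsilon)}2\int_0^T\frac{\gamma_W^2}\gamma=(1-O(\epsilon))\,\mu_W\int_0^T\frac{\phi^2}{\psi}\ge(1+3\alpha)\mu_W . \]
If $\chi_i$ indicates an edge inside $W$ at step $i$, then $\exp\sum_{j\le i}((1-e^{-\lambda})\pi_j-\lambda\chi_j)$ is a supermartingale. A small constant $\lambda>0$ thus shows that $\sum_i\chi_i\le(1+2\alpha)\mu_W$ has probability at most $n^Ce^{-c|W|}+e^{-c\mu_W}$. Conditioning on completion costs a constant factor, and $\mu_W=\Theta(|W|^2/n)$. This proves the bound for~$\GP$.

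Under $Q$, the $r$th factorial moment of $e_W$ vanishes for $2r>D_W$, and otherwise equals
\[ \prod_{0\le j<r}\frac{(D_W-2j)(D_W-2j-1)}{2(2m-2j-1)}\le\mu_W^r . \]
So $\E_Q(1+\alpha)^{e_W}\le e^{\alpha\mu_W}$. Markov's inequality and $Q(\text{simple})\ge c$ give the bound for~$\GU$.
\end{proof}

\subsection{Probabilities of small subgraphs}
Let $\cG_0$ be the event that the process completes and $|\Gamma_i/\gamma(\theta_{i-1})-1|\le\log^{-2}n$ for all early~$i$. By Lemma~\ref{lem:conc}, the probability of completing outside $\cG_0$ is $O(n^{-2})$. On $\cG_0$ we have
\begin{equation}\label{eq:early}
2/\Gamma_i=(1+O(\log^{-2}n))\,h_i\qquad\text{for early }i .
\end{equation}
Below, $\omega\ge1$ denotes a suitable non-decreasing function with two values: $1+o(1)$ on $(0,\theta^*]$, and a large constant on $(\theta^*,\infty)$.

\begin{lemma}[Trajectories of few vertices]\label{lem:traj}
Let $U\subseteq[n]$ with $|U|\le\log^2n$. For $v\in U$ let $J_v\subseteq[m]$ have size $d_v$, and suppose that $z$ steps lie in two of these sets. In either process, the probability that $\cG_0$ holds and each $v\in U$ receives its edges at the steps $J_v$ is at most
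\[ 2^{-z}\prod_{v\in U}\Bigl(\omega(\theta_{\max J_v})\,e^{-\theta_{\max J_v}}\prod_{i\in J_v}h_i\Bigr). \]
\end{lemma}
\begin{proof}
We multiply conditional probabilities step by step, discarding a history as soon as it violates the condition on~$\Gamma_i$. Before step $i$, the set $U$ has $u_i:=|\{v\in U:\max J_v\ge i\}|\le\Gamma_i$ unsaturated vertices, and $r_i\in\{0,1,2\}$ prescribed ones must be hit. The product over $i$ of the \emph{ideal factors} $2^{-\one\{r_i=2\}}h_i^{r_i}e^{-u_ih_i}$ is the claimed bound without~$\omega$. It remains to bound the losses.

If $r_i=0$, then the conditional probability is at most
\[ \frac{\binom{\Gamma_i-u_i}2+\Delta u_i}{\binom{\Gamma_i}2}\le\exp\Bigl(-\frac{2u_i}{\Gamma_i}+\frac{Cu_i}{k_i^2}\Bigr). \]
We charge $\exp((h_i-2/\Gamma_i)_++C/k_i^2)$ to each of the $u_i$ vertices. By~\eqref{eq:early}, the early steps charge a vertex $1+o(1)$ in total. By $2/\Gamma_i\ge1/k_i$ and~\eqref{eq:late}, the late steps charge it $O(1)$ in total. These bounds on the charges are deterministic.

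If $r_i$ is $1$ or $2$, then the conditional probability is at most $\Gamma_i/N_i$ or $1/N_i$, respectively. For early $i$ we have $u_ih_i=o(1)$, so by~\eqref{eq:N} and~\eqref{eq:early} this is at most $1+o(1)$ times the ideal factor. For late $i$ we have $u_ih_i=O(1)$, so it is at most $O(1)$ times the ideal factor. We charge this loss to a vertex that is hit, which happens at most $\Delta$ times per vertex. Finally, a late step charges $v$ only if $\theta_{\max J_v}>\theta^*$.
\end{proof}

For the relaxed process we now replace labels by continuous \emph{marks}. Let $t_e$ be uniform on $I_{\ell(e)}$, independently for all edges, and let $S_v:=\theta_{\sigma(v)}+\zeta_v$. Put $\delta:=(\log n)^{-1/2}$. Let $\cG$ be the event that $\cG_0$ holds, the final configuration $G$ is simple, $\zeta_v\le3\log n$ for all $v$, and $|T_i-\theta_i|\le\delta/3$ for all early~$i$.

Given a run in $\cG_0$ and an early $i$, the variable $T_i$ has mean $\theta_i+O(1/\log n)$. It is a sum of independent exponentials whose largest mean and total variance are $O(\log^{-10}n)$. By Bernstein's inequality, it follows that
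\begin{equation}\label{eq:G}
\Pr(\text{the process completes and is simple, but $\cG$ fails})=O(n^{-2}).
\end{equation}
On $\cG$ all marks are $O(\log n)$. Moreover, $\ell(e)\ge\ell(v)$ means $T_{\ell(e)}\ge T_{\sigma(v)}+\zeta_v$. So on $\cG$ a tight pair with edges $e,e'$ and vertices $v,v'$ satisfies
\begin{equation}\label{eq:tight}
\max\{t_e,t_{e'}\}+\delta>\min\{S_v,S_{v'}\}\qquad\text{or}\qquad\max\{t_e,t_{e'}\}>\theta^* .
\end{equation}

\begin{lemma}[Marked subgraphs]\label{lem:sub}
Let $F$ be a simple graph on $U\subseteq[n]$ with $|U|\le\log^2n$ and $r_v:=d_v-\deg_F(v)\ge0$ for $v\in U$. For every measurable function $f\ge0$ of the marks of $F$,
\[ \E\bigl[\one_{\cG}\one_{\{F\subseteq G\}}f\bigr]\le\int f\ \prod_{v\in U}\omega(S_v)\,p_{r_v}(S_v)\dd S_v\prod_{e=vw\in F}\frac{\one\{t_e<\min(S_v,S_w,\theta_m)\}}{\gamma(t_e)}\dd t_e . \]
\end{lemma}
\begin{proof}
Fix the values of the marks, which fixes $\ell(e)$ for $e\in F$. Given the sets $J_v$, the mark $S_v$ has density $e^{\theta_{\max J_v}-S_v}$ on $S_v>\theta_{\max J_v}$, and $t_e$ has density $1/h_{\ell(e)}$. Multiply by the bound of Lemma~\ref{lem:traj}. Each edge of $F$ contributes $h_{\ell(e)}/2$, which we bound by~\eqref{eq:h}, absorbing $e^{h_{\ell(e)}}$ into~$\omega$. Each vertex contributes at most $\omega(S_v)e^{-S_v}$ times the product of $h_i$ over its other $r_v$ steps. These steps satisfy $\theta_i<S_v$, so the products sum to at most $S_v^{r_v}/r_v!$.
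\end{proof}

\section{Counting results: deferred proofs}\label{sec:counting}
In this section we prove Lemma~\ref{lem:bad}. We assume $d\le3$ and put $\beta:=\max\{d-1,1\}\le2$.

\subsection{Clusters are subcritical}\label{sec:chain}
Along a path of ordinary vertices, the marks will be compared with the following Markov chain. From $S>0$, choose $t$ uniformly in $[0,S]$, and move to $\hat S$ with density $p_{d-1}/q_d(t)$ on $(t,\infty)$. Thus $\hat S$ is the $d$th point of a Poisson process, conditioned to exceed~$t$. Given $t$, its density is at most one, and $\hat S-t$ is stochastically dominated by a sum of $d$ exponentials.

Run two independent steps $S\to t\to\hat S$ and $S'\to t'\to\hat S'$, and let $\bar t:=\max\{t,t'\}$. In view of~\eqref{eq:tight}, we define
\[ \cA_\epsilon:=\bigl\{\bar t+\epsilon>\min\{S,S'\}\text{ and }\bar t+\epsilon>\min\{\hat S,\hat S'\}\bigr\},\qquad
\cB:=\{\bar t\le\theta_m\}\cap\bigl(\cA_\delta\cup\{\bar t>\theta^*\}\bigr), \]
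and the positive operator
\[ Kf(S,S'):=\beta\,\E\bigl[\one_{\cB}\,\omega(\hat S)\omega(\hat S')f(\hat S,\hat S')\bigr]. \]
Let $H(S,S'):=1+S^{3/2}+S'^{3/2}$.

\begin{lemma}[Contraction]\label{lem:contract}
There is a constant $\rho<1$ such that $K^iH\le C\rho^iH$ for all $i\ge0$.
\end{lemma}
\begin{proof}
We first treat $K_0f:=\beta\,\E[\one_{\cA_0}f(\hat S,\hat S')]$. By symmetry let $S\ge S'$, so that $\cA_0=\{t>S',\ \hat S'<t\}$ almost surely. Given $t\le S'$, the variables $t,t'$ are independent and identically distributed, and hence so are $\hat S,\hat S'$. Given $t,t'$ with $t>S'$ and the event $\hat S'\ge t$, the variables $\hat S,\hat S'$ again have the same law. On $\cA_0$ we have $\hat S>\hat S'$. Therefore
\begin{equation}\label{eq:KM}
\E\bigl[\one_{\cA_0}|\hat S-\hat S'|\bigr]=\E\hat S-\E\hat S'=\int_{S'}^S\int_0^1u\,\varphi'(ur)\dd u\dd r,\qquad\text{where }\varphi(t):=\E[\hat S\mid t].
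\end{equation}
For $d=1,2,3$, direct calculation shows that $\varphi'(t)$ equals
\[ 1,\qquad\frac{t^2+2t}{t^2+2t+1},\qquad\frac{t^4+4t^3+6t^2}{t^4+4t^3+8t^2+8t+4}, \]
respectively. So $\beta\int_0^1u\varphi'(ur)\dd u$ is continuous in $r\ge0$ and strictly less than one. Writing $V_0:=|S-S'|$, we get $K_0V_0\le V_0$ everywhere, and $K_0V_0\le(1-c_T)V_0$ for $S\le T$, where $c_T>0$ depends on~$T$.

Since $\E t^{3/2}=\frac25S^{3/2}$, we have $K_0H\le0.9H+C$. Fix $T$ such that $K_0H\le0.95H$ for $S>T$. For $S\le T$ we have $K_0H\le C_T\Pr(\cA_0)$, because $\cA_0$ is determined by $t,\hat S'$ and forces both to be at most~$T$. Also $\Pr(\cA_0)\le\frac{S-S'}S\cdot S=V_0$. Hence $V:=V_0+\eta H$ with $\eta:=c_T/(2C_T)$ satisfies $K_0V\le(1-c_T/2)V$ for $S\le T$, and $K_0V\le V-0.05\eta H$ for $S>T$. As $V=\Theta(H)$, we conclude that $K_0V\le(1-c)V$.

To pass to $K$, we claim that the event
\[ \cE:=(\cA_\delta\setminus\cA_0)\cup\bigl\{\bar t\le\theta_m,\ \max\{\hat S,\hat S'\}>\theta^*\bigr\} \]
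has probability $o(1)$, uniformly in $S\ge S'$. On $\cA_\delta\setminus\cA_0$ there are two possibilities. Either $\min\{\hat S,\hat S'\}\in[\bar t,\bar t+\delta)$, which has probability at most $2\delta$. Or $\bar t\in(S'-\delta,S']$ and $\min\{\hat S,\hat S'\}<S'+\delta$, which has probability at most $2\min\{\delta/S',S'+\delta\}=O(\sqrt\delta)$. Next, if $t\le\theta_m$ and $\hat S>\theta^*$, then $\hat S-t>\sqrt{\log n}$ or $t\in[\theta^*-\sqrt{\log n},\theta_m]$. By~\eqref{eq:late} both have probability $o(1)$, and the same applies to $t',\hat S'$. This proves the claim.

Finally, $\E V(\hat S,\hat S')^2\le CV^2$, so the Cauchy--Schwarz inequality gives
\[ KV\le(1+o(1))K_0V+C\sqrt{\Pr(\cE)}\,V\le\rho V \]
for a constant $\rho<1$. The lemma follows from $V=\Theta(H)$.
\end{proof}

To close cycles we need functions of exponential growth. Let
\[ g_0(S):=\frac{(1+S^{-1/2})\,e^{S/2}}{(1+S)^{(d+1)/2}},\qquad g_j(S):=\frac{e^{S/2}}{(1+S)^{j+(d+1)/2}}\quad(j\ge1), \]
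and write $K_{\ge j}:=\sum_{i\ge j}K^i$.

\begin{lemma}[Gaining powers of $S$]\label{lem:gain}
Regard all $g_j$ as functions of the same coordinate of $(S,S')$. Then $K_{\ge j}g_0\le C(g_j+H)$ for $j=0,1,2$, and $K_{\ge0}g_2\le C(g_2+H)$.
\end{lemma}
\begin{proof}
Since $q_d(t)=\Theta(e^{-t}(1+t)^{d-1})$, for $j\le2$ we have
\[ \E[g_j(\hat S)\mid t]\le Ce^{t/2}(1+t)^{-j-(d+1)/2}. \]
Averaging over $t\in[0,S]$ gives $Kg_j\le Cg_{j+1}$. For $j=1,2$ this implies $Kg_j\le g_j/2+C$. Iterating, and using Lemma~\ref{lem:contract} for the constant term, we get $K_{\ge0}g_j\le2g_j+CH$ for $j=1,2$. The remaining claims follow from $Kg_0\le Cg_1$, $K^2g_0\le Cg_2$ and $g_1\le g_0$.
\end{proof}

\subsection{Counting witnesses: proof of Lemma~\ref{lem:bad}}
\begin{proof}[Proof of Lemma~\ref{lem:bad}]
By~\eqref{eq:G} and $\tau=O(\log n)$ we may restrict to~$\cG$. By~\eqref{eq:h} we have $\tau\le1+\max\{t_{ab},t_{xy}\}$. In particular, $\tau\le2H$ at the marks of any root node. We use $\gamma\ge n_dq_d$ and $n_d\ge n/\Delta$ throughout.

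\smallskip\noindent\textbf{Empty clusters.}
If the cluster is empty and the labeling is bad, then two of $A,B,X,Y$ are special. There are $O(s^2n^2)$ choices for the four vertices, and $(a,x)$ falls into given vertices with probability $O(n^{-2})$. Apply Lemma~\ref{lem:sub} to the two edges, with $f=(1+t_{ab})(1+t_{xy})$. An edge $vw$ contributes at most $C\int(1+t)q_{d_v}q_{d_w}/\gamma=O(1/n)$. The total is $O(s^2/n^2)$.

\smallskip\noindent\textbf{Witnesses.}
Suppose now that the cluster is non-empty. Starting with its root nodes, add nodes in breadth-first order. Stop as soon as the vertices found so far span an edge other than the tree edges found so far, or depth $L:=\lceil\log^{3/2}n\rceil$ is reached. No vertex is repeated during this search. Indeed, the two vertices of a node differ, and an edge leading back to an earlier vertex would already have stopped the search. If the search never stops, then the cluster is clean, so in a bad labeling both sides report a block. Each block yields an edge from a cluster vertex to a special vertex, and these two edges differ. (For an empty side the edge is $ab$ or $xy$.)

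Consequently there are a root node $o_0$ and nodes $o_1,o_2$ of depth at most $L$, not necessarily distinct, and vertices $v_1\in o_1$, $v_2\in o_2$, such that one of the following holds:
\begin{enumerate}[(a)]
\item $o_1=o_2$ is at distance $L$ from $o_0$;
\item $v_1v_2$ is an edge of $G$ but not a tree edge of the subtree spanned by $o_0,o_1,o_2$;
\item $v_1\ne v_2$ have a common special neighbor;
\item $v_1,v_2$ are adjacent to special vertices $w_1\ne w_2$, respectively.
\end{enumerate}
The subtree spanned by $o_0,o_1,o_2$ consists of a center and three legs, of lengths $i_0,i_1,i_2\ge0$. The \emph{witness} consists of its two disjoint copies in $G$, one for each coordinate, together with the \emph{attachments} listed in (b)--(d). It has at most $\log^2n$ vertices.

\smallskip\noindent\textbf{Weight of a witness.}
Fix the leg lengths, and let $k=i_0+i_1+i_2+1$ be the number of nodes. Apply Lemma~\ref{lem:sub} and sum over the choice of ordinary vertices. Leave aside for now the attachments, the factors $\omega$ and the conditions $t_e<\theta_m$. Each copy then contributes at most the measure
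\[ n_d^k\prod_o\frac{(d)_{\deg o}\,p_d(S_o)}{S_o^{\deg o}}\dd S_o\prod_{e=oo'}\frac{\one\{t_e<\min(S_o,S_{o'})\}}{n_d\,q_d(t_e)}\dd t_e, \]
where $(d)_j$ is the falling factorial and degrees refer to the subtree. Since $d\,p_d(S)/S=p_{d-1}(S)$, this is $n_dd^{1-k}\prod_o(d)_{\deg o}$ times the law of our Markov chain, started at the center with density $p_d$ and run independently along the legs.

The two copies must also use corresponding points. At each node, the points used by the second copy arise from those used by the first by a rotation of $\mathbb Z/d\mathbb Z$. Points are assigned uniformly and independently at all vertices, and independently of the marks. So this happens with probability $d/(d)_{\deg o}$ at each node with $\deg o\ge1$. For $k\ge2$ the constants multiply to
\[ n_d^2d^2\prod_o(d-1)_{\deg o-1}\le n^2d^2\beta^{k-1}, \]
and the final bound also holds for $k=1$. The factor $n^2$ cancels against the probability $O(n^{-2})$ that $(a,x)$ makes $o_0$ a root node.

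By~\eqref{eq:tight}, the marks of any two adjacent nodes satisfy~$\cB$. Suppose that the attachments contribute a factor at most $\lambda f_1f_2$, where $f_j$ is a function of the marks at~$o_j$. Then the witnesses under consideration contribute at most
\begin{equation}\label{eq:witness}
C\lambda\,\bigl\langle K^{i_0}H\cdot K^{i_1}f_1\cdot K^{i_2}f_2\bigr\rangle,\qquad\text{where }\langle f\rangle:=\iint f(S,S')\,p_d(S)p_d(S')\dd S\dd S',
\end{equation}
to $\E[\tau\one_{\mathrm{Bad}\cap\cG}]$. The integral may be restricted to $S,S'=O(\log n)$. By Lemma~\ref{lem:contract}, summing over $i_0$ replaces $K^{i_0}H$ by~$CH$. We shall use that
\begin{equation}\label{eq:decay}
p_d(S)\,g_j(S)\,g_{j'}(S)\le C(1+S)^{-1-j-j'}\qquad\text{for }j,j'\ge0 .
\end{equation}
Terms containing at most one factor $g_j$ in each coordinate have a finite integral, since $p_dg_j$ is bounded and decays exponentially.

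\smallskip\noindent\textbf{Case (a).}
Here $i_0=L$, $i_1=i_2=0$ and $\lambda=f_1=f_2=1$, so the contribution is $O(\rho^L)=O(1/n)$.

\smallskip\noindent\textbf{Case (b).}
Let $\Psi(S):=\int_0^S\dd t/q_d(t)$. Then $\Psi(S)\le e^S$ and $\sqrt{\Psi(S)}/S\le Cg_0(S)$. An extra edge at an ordinary vertex $v$ multiplies its factor in Lemma~\ref{lem:sub} by at most $d/S_v$. Writing $S_j:=S_{v_j}$, the attachment contributes at most
\[ \frac{d^2\,\Psi(\min\{S_1,S_2\})}{n_dS_1S_2}\le\frac Cn\,g_0(S_1)g_0(S_2). \]
If $v_1,v_2$ lie in different copies, then by Lemma~\ref{lem:gain} the sum of~\eqref{eq:witness} over all leg lengths is at most
\[ \frac Cn\bigl\langle H\,(g_0(S)+H)(g_0(S')+H)\bigr\rangle=O(1/n). \]
If they lie in the same copy, then $i_1+i_2\ge2$, because $G$ is simple. So the sum is at most
\[ \frac Cn\bigl\langle H\bigl(2g_0K_{\ge2}g_0+(K_{\ge1}g_0)^2\bigr)\bigr\rangle\le\frac Cn\bigl\langle H\bigl(g_0(g_2+H)+(g_1+H)^2\bigr)\bigr\rangle=O(1/n), \]
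where we used~\eqref{eq:decay} and the integrability of $(1+S)^{3/2-3}$.

\smallskip\noindent\textbf{Case (c).}
Let $r=O(\log n)$ be the mark of the special vertex. Since
\[ \Psi(\min\{S_1,r\})\,\Psi(\min\{S_2,r\})\le e^r\sqrt{\Psi(S_1)\Psi(S_2)}, \]
summing over that vertex and integrating over $r$ gives the factor $Csn^{-2}(\log n)^\Delta g_0(S_1)g_0(S_2)$. By Lemma~\ref{lem:gain} and~\eqref{eq:decay}, the restricted integrals in~\eqref{eq:witness} sum to $O(\log^2n)$. The contribution is thus $O(sn^{-2}\log^{\Delta+2}n)=O(1/n+s^2/n^2)$.

\smallskip\noindent\textbf{Case (d).}
Summed over $w_j$, the $j$th attachment contributes at most
\[ \frac C{S_j}\sum_{w\text{ special}}\int_0^{S_j}\frac{q_{d_w}(t)}{n_d\,q_d(t)}\dd t\le\frac{Cs}n(1+S_j)^\Delta\le\frac{Cs}n\,g_2(S_j). \]
By Lemma~\ref{lem:gain} and~\eqref{eq:decay}, the total is $O(s^2/n^2)$. This completes the proof.
\end{proof}

\section{Contiguity criterion: deferred proofs}\label{sec:criterion}
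In this section we prove Theorem~\ref{thm:criterion}, writing $\cI=\cI(P)$. Note that for a simple $G$ and a point $a$, only $O(1)$ points $x$ make $G^{ax}$ non-simple.

\subsection{Entropy bound: proof of Theorem~\ref{thm:criterion}(i)}
\begin{proof}[Proof of Theorem~\ref{thm:criterion}(i)]
Reveal $G\sim P$ in $m$ rounds. In round $j$, pick a uniformly random unrevealed point $a_j$, and reveal its partner $b_j$ among the $r_j=2m-2j+1$ candidates. Let $\varrho_j$ be $r_j$ times the conditional probability of the partner found. Then $P(G)/Q(G)=\prod_j\varrho_j$.

Let $x_j$ be an independent uniform candidate, and set
\[ G':=G^{a_jx_j},\qquad\Xi_j:=\one_{\{G'\text{ simple}\}}\log_+\bigl(P(G)/P(G')\bigr). \]
Write $\E_j$ for expectation given the first $j$ rounds, and let $\pi_j:=\E_j\one_{\{G'\text{ simple}\}}$. As $x_j=b_j$ is allowed, $\pi_j\ge\max\{1/r_j,1-C/r_j\}\ge c$. Among the configurations containing the first $j-1$ revealed edges, $G\mapsto G^{a_jx}$ is a bijection from those containing $a_jb_j$ to those containing~$a_jx$. Summing over $x$ and using Jensen's inequality, we get
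\[ 1/\varrho_j\ge\E_j\bigl[P(G')/P(G)\bigr]\ge\pi_j\exp(-\E_j\Xi_j/\pi_j). \]
Hence $\log\varrho_j\le C(1-\pi_j+\E_j\Xi_j)$. Given $G$ and $x_j\ne b_j$, the pair $(a_j,x_j)$ is uniform among pairs of points in different edges. So $\E(1-\pi_j)=O(1/n)$ and $\E\Xi_j=O(\cI)$. Summing over $j$ completes the proof.
\end{proof}

\subsection{Positivity of the density: proof of Theorem~\ref{thm:criterion}(ii)}
Now assume $s=O(\sqrt n)$ and $\cI=O(1/n)$; constants may depend on the implicit constants here. Part~(i) and the entropy inequality $P(\cE)\log(1/Q(\cE))\le\KL(P\|Q)+\log2$ show that $Q_0(\cE)\to0$ implies $P(\cE)\to0$, for sets $\cE$ of simple configurations.

For the converse, let $f:=\min\{P/Q,1\}$. Since $Q_0(\cE)\le Q_0(f\le\eta)+CP(\cE)/\eta$, it suffices to show that every subsequence has a further subsequence along which $f$ converges in law under $Q_0$ to an almost surely positive limit. So we may assume that $d$ is fixed and that $n_j/\sqrt n\to\alpha_j$ for all $j\ne d$.

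A \emph{motif} is a cycle of ordinary vertices (possibly a loop or double edge), or a path with two distinct special ends and ordinary inner vertices. Its \emph{type} $\kappa$ records which of these it is, its length $k$, and for a path the degrees $j\le j'$ of its ends. Let $X_\kappa$ count the motifs of type~$\kappa$.

Define the \emph{complexity} of a connected subgraph as twice its cycle rank plus its number of special vertices. Under $Q$, the expected number of connected subgraphs of bounded size and complexity $z$ is $O(n^{1-z/2})$. So whp none has complexity at least three. Motifs have complexity two, and the union of two distinct intersecting motifs has more. Thus only disjoint motifs contribute to the limiting joint factorial moments of the~$X_\kappa$. As in~\cite{B80}, it follows that the $X_\kappa$ converge, jointly and with all moments, to independent Poisson variables $Z_\kappa$. The means for cycles and paths are
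\[ \frac{(d-1)^k}{2k}\qquad\text{and}\qquad\frac{jj'\alpha_j\alpha_{j'}(d-1)^{k-1}}{d\,(1+\one_{\{j=j'\}})}. \]
Let $\mathcal K$ be the set of types with positive mean, other than cycles of length one and two. Put $\bX=(X_\kappa)_{\kappa\in\mathcal K}$ and $\bZ=(Z_\kappa)_{\kappa\in\mathcal K}$. Under $Q_0$, the vector $\bX$ still converges to $\bZ$, and each other $X_\kappa$ vanishes whp.

\begin{lemma}[Motifs determine the density]\label{lem:motifs}
Along a subsequence, there are $[0,1]$-valued functions $\Phi_1,\Phi_2,\dots$, each depending on finitely many coordinates, such that $\limsup_n\E_{Q_0}|f-\Phi_D(\bX)|\le C/\sqrt D$ for all~$D$.
\end{lemma}
\begin{proof}
Under $Q$ with a random switching, the pair $(G,G^{ax})$ is exchangeable. Hence
\begin{equation}\label{eq:dirichlet}
\E_Q\bigl(f(G)-f(G^{ax})\bigr)^2\le2\,\E_P\bigl(1-P(G^{ax})/P(G)\bigr)_+\le2\cI+O(1/n)=O(1/n).
\end{equation}
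Let $\mathcal V_D$ be the span of the indicators $\one_{\{M\subseteq G\}}$, over partial matchings $M$ with at most $D$ edges. Let $f_D$ be the projection of $f$ onto $\mathcal V_D$ in $L^2(Q)$.

A random switching acts on $G$ like a uniformly random transposition of the $N=2m$ points. On an irreducible $S_N$-module of shape $\lambda$, the average transposition acts as the scalar
\[ \frac1{N(N-1)}\sum_j\lambda_j(\lambda_j-2j+1)\le\frac{\lambda_1-1}{N-1}, \]
see~\cite{DS}. If $\lambda_1\ge N-D$, then by the branching rule the module is generated by a vector that is invariant under all permutations fixing some $D$ points. Such a function of $G$ depends only on the edges inside these $D$ points, so the module lies in~$\mathcal V_D$. All other shapes have eigenvalue at most $1-D/N$. Thus~\eqref{eq:dirichlet} gives $\E_Q(f-f_D)^2\le C/D$.

Both $f$ and $\mathcal V_D$ are invariant under symmetries, and hence so is~$f_D$. It is therefore a linear combination of counts of subgraphs with at most $D$ edges, where each vertex $v$ is colored by~$d_v$. By induction on the number of components, these counts are polynomials in the counts of connected such subgraphs. The latter are determined by the number of colored balls of radius $D$ of each isomorphism type.

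Call a motif of length at most $2D+1$, or a special vertex in no such motif, a \emph{core}. Whp no connected subgraph with at most $20D$ edges has complexity three or more. In that case each ball meets at most one core, and the balls meeting none look like balls in the $d$-regular tree. Furthermore, the $2D$-neighborhood of a core is determined by its type or degree, and the number of single-vertex cores of each degree is determined by $\bd$ and the motif counts. So under $Q_0$, whp $f_D$ equals a function $\Phi_{n,D}$ of a fixed finite set of coordinates of~$\bX$. Truncate these functions to $[0,1]$, and pass to a subsequence along which $\Phi_{n,D}\to\Phi_D$ pointwise for every~$D$. Tightness of $\bX$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(ii)]
By Lemma~\ref{lem:motifs}, the variables $\Phi_D(\bZ)$ form a Cauchy sequence in~$L^1$. Let $\Phi(\bZ)$ be its limit. Then $f$ converges in law to $\Phi(\bZ)$ under~$Q_0$. Also $\E\Phi(\bZ)>0$, since $\E_{Q_0}f\ge\E_Qf\ge\frac12e^{-\KL(P\|Q)}$. We claim that for each $\kappa\in\mathcal K$, with unit vector $\mathbf e_\kappa$, almost surely
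\begin{equation}\label{eq:inv}
\Phi(\bZ)>0\quad\Longleftrightarrow\quad\Phi(\bZ+\mathbf e_\kappa)>0 .
\end{equation}
This makes the event $\{\Phi(\bZ)>0\}$ independent of every finite set of coordinates. By Kolmogorov's zero--one law it then has probability one, as required.

To prove~\eqref{eq:inv}, take $G\sim Q_0$ and create a motif of type $\kappa$ by one switching $G^+:=G^{ax}$, chosen as follows.
\begin{itemize}
\item For a cycle of length $k$, take a random non-backtracking walk with $k+1$ edges, starting from a uniform point. Let $ba$ be its first edge and $xy$ its last, in the direction of travel.
\item For a path of length $k$ with end degrees $j,j'$, let $a$ be a uniform point of a vertex of degree~$j$. Let $xy$ be the last edge of a random non-backtracking walk with $k$ edges, starting from a uniform point of a vertex of degree~$j'$.
\end{itemize}
Whp the neighborhoods of any fixed radius of the starting vertices are trees that contain no other special vertex, and in the second case they are disjoint. So whp the construction succeeds, $G^+$ is simple, and $ax$ lies in a new motif of type~$\kappa$. We discard all other outcomes. Whp also $\bX(G^+)=\bX(G)+\mathbf e_\kappa$ in any fixed finite set of coordinates.

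Given $G$, each pair $(a,x)$ is chosen with probability $O(1/n)$; for paths this uses $n_jn_{j'}=\Theta(n)$. This has two consequences. First, a given outcome $G'$ arises from $O(nX_\kappa(G'))$ configurations, so $\Pr(G^+=G')\le CX_\kappa(G')Q_0(G')$. By Cauchy--Schwarz and Lemma~\ref{lem:motifs},
\[ \limsup_n\E\bigl|f(G^+)-\Phi_D(\bX(G^+))\bigr|\le C_\kappa D^{-1/4}. \]
The law of $\bZ+\mathbf e_\kappa$ is absolutely continuous with respect to that of $\bZ$, so $\Phi_D(\bZ+\mathbf e_\kappa)\to\Phi(\bZ+\mathbf e_\kappa)$ in probability. Hence $(f(G),f(G^+))$ converges in law to $(\Phi(\bZ),\Phi(\bZ+\mathbf e_\kappa))$.

Second, the law of $(G,G^+)$ is at most $Cn$ times the law of $(G,G^{ax})$ for $G\sim Q$ and a random switching. Under the latter law, Markov's inequality gives, for $0<\eta'<\eta<1$,
\[ \Pr\bigl(G^{ax}\text{ simple},\ f(G)>\eta,\ f(G^{ax})<\eta'\bigr)\le\frac{\cI}{\eta\log(\eta/\eta')}. \]
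By exchangeability, the same holds with $G$ and $G^{ax}$ interchanged. So the probability that one of $\Phi(\bZ),\Phi(\bZ+\mathbf e_\kappa)$ exceeds $\eta$ while the other is below $\eta'$ is at most $C_\kappa/(\eta\log(\eta/\eta'))$. Letting $\eta'\to0$ and then $\eta\to0$ proves~\eqref{eq:inv}.
\end{proof}

\section{Epilogue: intermediate degrees}
Together with~\cite{HM}, our results leave Wormald's conjecture open for $4\le d\le30$. The assumption $d\le3$ enters our proof only through Lemma~\ref{lem:contract}. There the branching factor $d-1$ competes with the factor $\int_0^1u\varphi'(ur)\dd u<\frac12$ from~\eqref{eq:KM}. We expect the clusters to be supercritical for $d\ge4$. Proving contiguity in that range would then require exploiting cancellation between the failed swaps, rather than just showing that they are rare.

\appendix
\section{Appendix: proof of Lemma~\ref{lem:transfer}}\label{sec:transfer}
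\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Let $\nu^{\rm st}$ and $\nu^*$ be the unconditioned laws of the two processes, restricted to runs that complete and are simple. The total mass of $\nu^{\rm st}$ is at least $c$, by~\cite[Appendix~A.3]{MSW}. Let $e_i$ count the edges present before step $i$ that have two unsaturated ends, and put $\Lambda:=\sum_ie_i/k_i^2$. In the standard process $N_i=\binom{\Gamma_i}2-e_i$, so~\eqref{eq:Gamma} and~\eqref{eq:N} give
\begin{equation}\label{eq:ratio}
1\le\nu^{\rm st}/\nu^*=\prod_i(1+e_i/N_i)\le e^{C\Lambda}.
\end{equation}

Fix vertices $v\ne w$ and steps $j<i$. If $v$ is hit at step $j$ and is unsaturated before step $i$, then $d_v\ge2$ and its last edge arrives at a step $l\ge i$. Note that
\[ \sum_{l\ge i}h_le^{-\theta_l}\frac{\theta_{l-1}^{d_v-2}}{(d_v-2)!}\le q_{d_v-1}(\theta_{i-1})\le\frac{Cq_{d_v}(\theta_{i-1})}{1+\theta_{i-1}}. \]
Apply Lemma~\ref{lem:traj} to the standard process with $U=\{v,w\}$, and sum over $v,w,j$. Using $\gamma(\theta_{i-1})\le2k_i$ and~\eqref{eq:h}, we obtain
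\[ \E[e_i\one_{\cG_0}]\le\frac{C\gamma(\theta_{i-1})^2}{(1+\theta_{i-1})^2}\sum_{j<i}h_j^2\le\frac{Ck_i}{(1+\log(m/k_i))^2}. \]
Summing over dyadic ranges of $k_i$ gives $\E[\Lambda\one_{\cG_0}]=O(1)$. Since always $\Lambda=O(\log n)$, it follows that $\int\Lambda\dd\nu^{\rm st}=O(1)$. By~\eqref{eq:ratio} and Markov's inequality, every event $\cE$ and every $M>0$ satisfy
\[ \nu^*(\cE)\le\nu^{\rm st}(\cE)\le e^{CM}\nu^*(\cE)+C/M . \]
Taking $M$ to be a large constant shows that $\nu^*$ has total mass at least~$c$. After normalizing, the same two inequalities give $P^{\rm st}\ge cP^*$ and contiguity.
\end{proof}

\end{document}
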